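# The hydrodynamic limit of the dimer integrable system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The discrete flow of the dimer integrable system on the square lattice is the octahedron recurrence, a deterministic dynamics in two space dimensions. We prove that it has a hydrodynamic limit at the Euler scale. If the initial weights, random or not, have a local surface tension, then so do the weights at every later time, and it depends only on the initial surface tension. Where the limit is smooth, it solves a Vlasov equation coupled to the Monge–Ampère equation.

## 1. Introduction

Periodic dimer weights determine a spectral curve and a divisor on it [KO]. Goncharov and Kenyon [GK] showed that the weights form the phase space of an integrable system, whose discrete flows preserve the curve. The weights can be recovered from the spectral data by theta functions [F] or by rational functions [GGK], and this solves the dynamics on a torus of fixed size.

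Now let the size $n$ of the torus grow, let the local statistics of the weights vary on the scale $n$, and run the flow for a time of order $n$. The genus is of order $n^2$, and the inverse spectral map gives no evident description of the weights near a given point. The local form of the conserved quantities is a surface tension $\sigma(x,s)$, a convex function of a slope $s$ at each position $x$. For periodic weights it is Legendre dual to the Ronkin function of the curve [KOS]. The question is whether $\sigma$ evolves autonomously.

For modulated periodic data this is the subject of Krichever's formal averaging method [Kr]. For random data it is the subject of generalized hydrodynamics [BCDF, CDY]. Theorems in one space dimension include those of Lax and Levermore [LL], Croydon and Sasada [CS], and Aggarwal and Nicoletti [AN]. The last treats the Toda lattice at small density. In two dimensions, Quastel and Rodriguez [QR] obtained weak zero-dispersion limits for KP-II from a variational formula for the tau function. The analogous formula here comes from [Sp] and [CKP], and it controls finitely many local averages. We determine the whole function $\sigma(x,\cdot)$, for all times, with no smallness, smoothness or local equilibrium assumption. The precise statement is Theorem 3.1.

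The proof solves a macroscopic inverse problem. At time $t$, take a small Aztec diamond containing a dislocation. Its partition function turns out to be a double-dimer partition function with prescribed connections at infinity. Such functions are conserved, so it can be evaluated at time $0$. The force on the dislocation then measures $\nabla_s\sigma$ at the local slope of the diamond. The Harnack property of spectral curves implies that every slope occurs.

We treat the square lattice only. We do not prove that the limit is smooth: the differential equation in Theorem 3.2 is derived wherever it is.

Section 2 contains background, Section 3 the results, and Section 4 examples. The proofs occupy Sections 5–8. Appendix A establishes the variational principle in the generality we need.

## 2. Background

### 2.1. The dynamics

Put $d_\pm=(\pm1,1)$, $e_2=(0,1)$ and $L_t=(t,t)+2\mathbb Z^2$. The octahedron recurrence for positive numbers $T(x,t)$, $x\in L_t$, is
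$$T(x,t+1)T(x,t-1)=\sum_\pm T(x+d_\pm,t)\,T(x-d_\pm,t).\tag{1}$$
The elementary squares of $L_t$ are called *plaquettes*. Their centers form $L_{t+1}$. The midpoints of their sides are the vertices of a square grid $\Gamma_t$ with faces $L_t\cup L_{t+1}$. The edge between faces $f,f'$ is given weight $1/(T(f)T(f'))$.

Change gauge by the factor $T(u-e_2,t)$ at each vertex $u\in L_t+e_2$, and by $T(u+e_2,t+1)$ at every other vertex $u$. For $u\in L_t+e_2$, the edges from $u$ to $u-d_\pm$ now have weight $1$. Let $a_\pm(u,t)$ be the weights of the edges from $u$ to $u+d_\pm$, and let $q_\pm=a_\pm/(a_++a_-)$. Substitution in (1) gives
$$a_\pm(u-d_\pm,t+1)=a_\pm(u,t)\,\frac{q_\pm(u-2e_2,t)}{q_\pm(u,t)},\qquad q_\pm(x-e_2,t-1)=\frac{T(x+d_\pm,t)T(x-d_\pm,t)}{T(x,t+1)T(x,t-1)}.\tag{2}$$
These are the coordinates of [DV]. Any positive $a_\pm(\cdot,0)$ comes from some $T$. For periodic weights, (2) conserves the sums of $a_++a_-$ and of $\log a_\pm$ over a period. Hence the mean of $|\log a_\pm|$ stays bounded.

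### 2.2. Height functions and shuffling

Dimer covers of $\Gamma_t$ are encoded by height functions $H(x,t)\equiv x_1+x_2+t \pmod 4$ on its faces, satisfying
$$H(x,t+1)-H(x\pm d_+,t)\in\{-1,3\},\qquad H(x,t+1)-H(x\pm d_-,t)\in\{1,-3\}.$$
The increments $\pm3$ mark the dimers. We interpolate $H$ linearly on four triangles in each plaquette.

The restriction of $H$ to $L_t$ is a *layer*. Its increments are $\pm2$, so slopes lie in the Newton polygon $N=[-1,1]^2$. The weight of a layer on a rectangle is the total weight of its extensions to the centers. If $\nabla h\in N$, rounding $h$ down to the prescribed residues gives a layer $\lfloor h\rfloor$.

Consider a plaquette with center $x$ and corners $A,A'=x\pm d_+$ and $B,B'=x\pm d_-$. Give a choice of central height the weight $T(\text{center})^{1-\#}\prod T(\text{corner})^{-1}$, where $\#$ counts the dimers of the plaquette and the product is over the corners they face. Write $T_\pm=T(x,t\pm1)$ and $\Pi=T(A)T(A')T(B)T(B')$. Summing over the central height and using (1) gives:

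| heights at $A,A';B,B'$ | center at time $t+1$ | center at time $t-1$ |
|---|---|---|
| $m,m;\ m+2,m+2$ | $T_-/\Pi$ | $T_-$ |
| $m+2,m+2;\ m,m$ | $T_+$ | $T_+/\Pi$ |
| $m-2,m+2;\ m,m$ | $1/T(A)$ | $1/T(A')$ |
| $m,m;\ m-2,m+2$ | $1/T(B')$ | $1/T(B)$ |

In each row the ratio of the two entries is
$$\prod_{\text{sides }AB}\big(T(A)T(B)\big)^{(H(A)-H(B))/4}.\tag{3}$$
These factors cancel between adjacent plaquettes.

The conditional law of one layer given its neighbor is domino shuffling [EKLP, P]. In the *forward chain*, $H(x,t+1)$ equals $\max(H(A),H(A'))-1$ with probability $q_+(x-e_2,t-1)$, and $\min(H(B),H(B'))+1$ otherwise. In the *backward chain*, $H(x,t-1)$ equals $\min(H(A),H(A'))+1$ with the same probability, and $\max(H(B),H(B'))-1$ otherwise. Both chains are monotone.

### 2.3. Surface tension

We divide positions, times and heights by $n$. Macroscopic data stand for any lattice data converging to them, with heights shifted by bounded constants to have the right residues. For a sequence of edge weightings $w$, put
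$$\nu_n=n^{-2}\sum_e(1+|\log w_e|)\,\delta_{e/n}.$$
Let $Z(Q,s)$ be the total weight of the layers on a square $Q$ with boundary values $\lfloor s\cdot x\rfloor$.

**Definition 2.1.** The weightings *converge to* $\sigma$ if, for every dyadic square $Q$ and rational $s\in N^\circ$, the limit $m(Q,s)=\lim -n^{-2}\log Z(Q,s)$ exists, and $m(Q,s)/|Q|\to\sigma(x,s)$ as $Q$ shrinks to $x$, for a.e. $x$. They *have surface tension* $\sigma$ if every convergent subsequence converges to $\sigma$.

Let $\mathcal S$ be the set of continuous convex functions on $N$ with $\det D^2\sigma\ge c_0:=(\pi/16)^2$ a.e. Boundary values are *flexible* if they have an extension whose gradient, locally in the interior, lies in a compact subset of $N^\circ$.

**Proposition 2.2.** *Suppose that the measures $\nu_n$ are locally bounded.*

1. *Every subsequence has a convergent subsequence. Its limit satisfies $\sigma(x,\cdot)\in\mathcal S$ for a.e. $x$.*
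2. *Suppose that the surface tension is $\sigma$ and that all limit points of $\nu_n$ are absolutely continuous near a rectangle $U$. Then the layers within $\delta$ of a function $h$ with $\nabla h\in N$ have total weight*
$$\exp\big(-n^2(I(h)+o(1))\big),\qquad I(h)=\int_U\sigma(x,\nabla h)\,dx,$$
*as $n\to\infty$ and then $\delta\to0$. If the boundary values of $h$ are flexible, this remains true when extendable lattice boundary values converging to them are imposed.*
3. *Suppose that the weightings converge to $\sigma$. For a.e. $x$, magnify the $n_j$-th weighting by $2^j$ about the lower left corner of the dyadic square of side $2^{-j}$ containing $x$. If $n_j$ grows fast enough, the new sequence satisfies the hypotheses of part 2 with the constant surface tension $\sigma(x,\cdot)$.*

The proof is in Appendix A. We call the sequence in part 3 a *blow-up* at $x$.

## 3. The main theorem

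A sequence of $2n\mathbb Z^2$-periodic initial weights, with $n\to\infty$ through any set of integers, is *admissible* if:

- the means of $a_\pm$ are bounded;
- the functions $\log a_\pm$ are uniformly integrable for normalized counting measure;
- it has a surface tension $\sigma_0$.

By Proposition 2.2, the first two conditions imply the third along a subsequence.

**Theorem 3.1.** *For admissible initial weights and every $t\ge0$, the weights at macroscopic time $t$ have a surface tension $\sigma_t$. The measures $n^{-2}\sum_u\log a_\pm(u)\,\delta_{u/n}$ at that time converge weakly to measures $\alpha^t_\pm$. Both $\sigma_t$ and $\alpha_\pm^t$ depend only on $\sigma_0$.*

The proof reconstructs $\sigma_t$ from variational problems for $\sigma_0$; see (6), (7) and Section 7.

For a continuous function $D$ on a square, define its *saddle value*
$$\mathfrak S(D)=\sup_\gamma\min_\gamma D,$$
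where $\gamma$ runs over paths from the northwest corner to the southeast corner. For $\sigma\in\mathcal S$, let $G$ minimize $\int\sigma(\nabla G)$ on $Q_0=[-1,1]^2$ with boundary values $-y_1y_2$. This is the limit shape of the Aztec diamond. The *velocity* of $\sigma$ is
$$v(s)=\mathfrak S\big(G(y)-s\cdot y\big).$$
By Proposition 5.2 it is a distributional solution of the linearized Monge–Ampère equation
$$\operatorname{cof}(D^2\sigma):D^2v=0\ \text{ in }N^\circ,\qquad v=s_1s_2\ \text{ on }\partial N.\tag{4}$$

**Theorem 3.2.** *Let $\Omega$ be an open set in space-time. Suppose that $\alpha^t_\pm$ are absolutely continuous on its time slices and that $\sigma=\sigma_t(x,s)$ is continuous on $\Omega\times N$. Let $v(x,t,\cdot)$ be the velocity of $\sigma_t(x,\cdot)$. On $(x,s)$-space put*
$$\omega=d\sigma_{s_1}\wedge dx_2-d\sigma_{s_2}\wedge dx_1,\qquad \Xi=\nabla_xv\cdot\partial_s-\nabla_sv\cdot\partial_x .$$
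*Then $\partial_t\omega+\mathcal L_\Xi\,\omega=0$ on every open subset of $\Omega\times N^\circ$ where $\sigma$ and $v$ are smooth. In particular, on such a set,*
$$\partial_tf+\nabla_xv\cdot\nabla_sf-\nabla_sv\cdot\nabla_xf=0,\qquad f=\det D_s^2\sigma.\tag{5}$$

The form $\omega$ determines $D_s^2\sigma$, and hence $v$. So the equation for $\omega$ is closed.

## 4. Examples

**Example 4.1.** Let $a_\pm(u,0)=A_\pm(u/n,\xi_u)$ on a fundamental domain, where the $\xi_u$ are independent and identically distributed. Suppose that $A_\pm$ is piecewise continuous in its first argument and that $\sup_x(A_\pm+|\log A_\pm|)$ is integrable. By the subadditive ergodic theorem [AK], the sequence is almost surely admissible, and $\sigma_0(x,\cdot)$ is the quenched surface tension of the law at $x$. Thus $\sigma_t$ is deterministic. Taking $\xi$ periodic gives modulated finite-gap data of any genus. Theorem 3.1 applies to these also after shocks form.

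**Example 4.2.** If $\sigma_0$ does not depend on $x$, then $\sigma_t=\sigma_0$. Indeed, replace the $n$-th weighting by the $m$-th, where $m$ divides $n$ and tends to infinity slowly. By the last step of Appendix A, the new sequence has the same initial surface tension. Its surface tension is conserved, because its spectral curve [GK] and the sums of $\log a_\pm$ are. Now apply Theorem 3.1.

Lemma 8.1 then shows that $v$ is the speed of growth of domino shuffling for independent identically distributed weights with any law allowed in Example 4.1. For periodic weights this speed was studied in [Z, BT, CT].

## 5. The Aztec diamond

The first lemma is a form of Alexandrov's strict convexity argument.

**Lemma 5.1.** *If $\sigma\in\mathcal S$ is affine on a segment, then the segment lies in $\partial N$, and at its midpoint the derivative of $\sigma$ toward $N^\circ$ is $-\infty$. If $\sigma(x,\cdot)\in\mathcal S$ a.e. and $\sup_s|\sigma|$ is integrable, then $I$ has a unique minimizer for flexible boundary values.*

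*Proof.* Take coordinates $(z,\tau)$ in which the segment is $|z|\le1$, $\tau=0$. Suppose that a transversal derivative at $0$, on the side $\tau>0$, is finite. After subtracting an affine function, $\sigma\ge0$ on this side, $\sigma(z,0)=0$ and $\sigma(0,\tau)=o(\tau)$. By convexity $\sigma=o(\tau)$ uniformly for $|z|\le\frac12$. The subgradients on the box $|z|<\frac14$, $0<\tau<\varepsilon$ therefore fill an area $o(\varepsilon)$. This contradicts $\det D^2\sigma\ge c_0$.

If two minimizers differ, then on a set of positive measure the gradient of their average is such a midpoint. Moving the average toward a flexible extension changes $I$ with derivative $-\infty$, which is impossible. ∎

Regularity results such as [DS] assume that $\sigma$ is smooth off a finite set. We have only $\sigma\in\mathcal S$.

**Proposition 5.2.** *Let $\sigma\in\mathcal S$. Its velocity satisfies (4). For each $s\in N^\circ$ there is $y\in Q_0^\circ$ such that $G$ is $C^1$ near $y$, $\nabla G(y)=s$, and $v(s)=G(y)-s\cdot y$. The size of the neighborhood and the modulus of continuity of $\nabla G$ depend only on $\sup|\sigma|$ and $\operatorname{dist}(s,\partial N)$.*

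*Proof.* **Smooth approximations.** Dilate and mollify $\sigma$ to get functions $\sigma_j\to\sigma$ that are smooth near $N$. Since $\sqrt{\det}$ is concave, we may take $\sigma_j\in\mathcal S$. Let $v_j$ solve (4) for $\sigma_j$. At each corner the boundary values are those of one affine function and the angle is less than $\pi$, so $v_j\in C^1(N)$.

Up to a reflection, $y=-\nabla v_j$ is a nonconstant quasiregular map [GT, Chapter 12], so it is open and discrete. It sends the four sides of $N$ into the four lines $y_i=\pm1$. Being bounded and open, it therefore maps $N^\circ$ properly onto $Q_0^\circ$. Its degree is $\pm1$, so it is a homeomorphism of the interiors.

It is also a diffeomorphism. At a zero of $\det D^2v_j$ the whole Hessian vanishes, by (4). The first nonaffine Taylor term is then harmonic of degree at least three in suitable linear coordinates [HW], contradicting injectivity.

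The function $G_j(y)=v_j(s)+s\cdot y$ has gradient $s$ and boundary values $-y_1y_2$. Equation (4) is its Euler–Lagrange equation. So $G_j$ is the minimizer for $\sigma_j$, and $G_j\to G$ uniformly by Lemma 5.1.

For fixed $s\in N^\circ$, the function $G_j-s\cdot y$ is strictly monotone on each side of $Q_0$. Its only critical point is a nondegenerate saddle, and the four level arcs from it must end on different sides. Hence $v_j(s)=\mathfrak S(G_j-s\cdot y)\to v(s)$ uniformly. Since cofactor matrices of Hessians are divergence free, (4) passes to the limit in the form $\int v\operatorname{cof}(D^2\sigma):D^2\varphi=0$.

**Equicontinuity.** Fix $s$, and put $y=-\nabla v_j(s)$. Define a map $\Phi=(P,P^*)$ on $N$ by
$$P(s')=v_j(s')+y\cdot s'-G_j(y),\qquad \nabla P^*=D^2\sigma_j\,\nabla^\perp P,\qquad P^*(s)=0 .$$
The second equation is solvable by (4). The Jacobian of $\Phi$ is $J=\langle D^2\sigma_j\nabla^\perp P,\nabla^\perp P\rangle$. Since $\det D^2\sigma_j\ge c_0$,
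$$|D\Phi|^2\le(1+c_0^{-1})\,\Delta\sigma_j\;J .$$
The function $P$ is affine on each side of $N$ and has no closed level curves. So a generic level set consists of at most two arcs, and $P^*$ is strictly monotone on each. Thus $\Phi$ takes almost every value at most twice.

The alternating sum of $P$ over the corners of $N$ is $4$, and $|\nabla P|\le3$. Hence $|P|\ge\frac12$ on a disc of fixed radius at a fixed distance from $\partial N$. Let $N'\Subset N^\circ$ be a fixed square containing all such discs and a neighborhood of $s$. By convexity, $\sup_{N'}|\nabla\sigma_j|$ and $\int_{N'}\Delta\sigma_j$ are bounded.

Let $\eta$ be small, and suppose that $\nabla G_j$ reaches distance $\eta$ from $s$ along a segment of length $\delta$ issuing from $y$. Let $K$ be the arc it traces until then. Integration by parts along the segment gives $|\Phi|\le C\delta$ on $K$. Let $\psi$ be $\log|\Phi|$ truncated to $[\log C\delta,\log\frac12]$, an interval of length $\ell$. Each intermediate level set of $\psi$ separates $K$ from the disc in $N'$, so it has length at least $c\eta$. By the coarea formula,
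$$c\eta\,\ell\le\int_{N'}|\nabla\psi|\le C\Big(\int_{N'}\Delta\sigma_j\Big)^{1/2}\Big(\int_{C\delta<|\Phi|<1/2}\frac J{|\Phi|^2}\Big)^{1/2}\le C\sqrt\ell .$$
Therefore $\delta\ge e^{-C/\eta^2}$, uniformly in $j$ and locally uniformly in $s$. By properness $y$ stays away from $\partial Q_0$, and the gradients $\nabla G_j$ are equicontinuous near it. Passing to a subsequence finishes the proof. ∎

## 6. Conserved partition functions

### 6.1. Ends

Call a layer on the plane *tame* if, outside a bounded set, it has the forms
$$x_1+\varphi_1(x_2),\qquad -x_2+\varphi_2(x_1),\qquad -x_1+\varphi_3(x_2),\qquad x_2+\varphi_4(x_1)$$
in four overlapping sectors to the east, north, west and south. Its germ at infinity is its *end*. Shuffling acts deterministically on ends, translating the profiles $\varphi_i$. We use this to identify ends at different times.

In a tame dimer cover, all but finitely many faces carry exactly one dimer. So it has a well-defined weight $\prod_fT(f)^{1-\#(f)}$, as in [Sp].

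Two covers $h_1,h_2$ superpose to doubled edges, loops and infinite paths. The loops and paths are level lines of $D=h_1-h_2$, and the paths define a pairing at infinity. The next lemma is a version of the invariance of Temperley–Lieb immanants under local moves; compare [RS, La].

**Lemma 6.1.** *The total weight of the covers with a given end is independent of $t$, and shuffling maps their Boltzmann measures to one another. The total weight of the pairs with given ends and a given pairing is also independent of $t$.*

*Proof.* Fix the layers at time $t$ and sum over time $t+1$ or $t-1$. The results agree because the factors (3) cancel.

The two layers determine the connections in a plaquette unless $D$ alternates around it. In that case the layers are in the first two rows of the table; say $h_1$ is in the first. Then $D$ takes the same value at the center as at $A,A'$ with probability $q_+$, in both time directions. So the law of the pairing is the same. ∎

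Consider a ratio of products of these partition functions in which the edge multiplicities cancel near infinity. We call it a *cross-ratio*. It is gauge invariant, so it can be computed at any time with the weights $a_\pm$ in any large box.

For $X=(p,t)$, let $F_X$ be the layer $|x_1-p_1|-|x_2-p_2|$ at time $t$. Any layer with the same end is at least $F_X$, by the Lipschitz bound along rows, and at most $F_X$, by the bound along columns. So $F_X$ is the only such layer. Its weight is $T(X)$.

The same bounds force the layers with this end at time $t+r$ outside the square $p+|r|Q_0$. On its boundary they equal $-(x_1-p_1)(x_2-p_2)/r$. This is the Aztec diamond with *apex* $X$, and Lemma 6.1 recovers Speyer's formula for $T(X)$. Let $G_X$ be its limit shape at time $0$, extended by the forced values. By Proposition 2.2 and Lemma 5.1, $G_X$ exists and depends only on $\sigma_0$.

### 6.2. Diamonds with a slit

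Let $R$ be a translate of $[-r,r]\times[-r-k,r+k]$ whose interior contains the slit $\{p_1\}\times[p_2-k,p_2+k]$. On the lattice we take $k$ even. A *slit function* is a pair of layers $h^E,h^W$ on the parts of $R$ east and west of the line $x_1=p_1$, such that:

- on that line, $h^W-h^E=2\operatorname{median}(-k,x_2-p_2,k)$;
- the tangential derivative is $-1$ on the north and east sides of $R$, and $+1$ on the south and west sides;
- the value at the southeast corner is $r$.

Let $Z(R,p)$ be their total weight at time $t$. For $k=0$ this is an Aztec diamond.

Any height function of the Aztec diamond gives a slit function. Cut it along a horizontal line and insert a band of width $2k$, with vertical slope $-1$ east of the slit and $+1$ west of it.

Take $r=1$ and center $0$, apply this to $-x_1x_2$, and add $\varepsilon(x_1-p_1)(1-x_1^2)\psi(x_2)$. Here $\psi$ has compact support in $(-1-k,1+k)$ and $\psi'=1$ on the band. For small $\varepsilon$, the resulting slit function has gradient locally in a compact subset of $N^\circ$ off the slit. So the variational principle holds for $Z(R,p)$; see Appendix A.

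Extend a slit function $h$ to the plane by four planes arranged in a pinwheel around $R$. Their slopes are $(1,-1)$, $(-1,-1)$, $(-1,1)$, $(1,1)$, on the quadrants adjoining the east, north, west and south sides and opening to the northeast, northwest, southwest and southeast. Define $F$ by
$$F^E=(x_1-p_1)-|x_2-p_2-k|,\qquad F^W=-(x_1-p_1)-|x_2-p_2+k| .$$
Its jump is opposite to that of $h$. So the dimers of $h$ and $F$ together cover every vertex twice. Their infinite paths escape in four bundles, to the east, north, west and south.

Let $\mathcal C(R,p)$ be the set of all double-dimer configurations that agree with this one near infinity and in which no path has both ends in the same bundle.

**Lemma 6.2.** *Superposition with $F$ is a bijection from slit functions onto $\mathcal C(R,p)$. These configurations have no loops. The pairing determines, and is determined by, the height $\lambda=h^E(p+ke_2)$.*

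*Proof.* Cut the plane along the line $x_1=p_1$ and the two horizontal creases of $F$. Each of the four resulting quadrants contains one bundle. In each, $F$ is a plane of extremal slope, so $h-F$ is monotone in both coordinates. Its level lines run from the boundary of the quadrant to infinity. Hence every path crosses the cut once and joins two different bundles. The paths crossing the slit join east to west. The number of paths crossing the eastern crease is an affine function of $\lambda$, and it fixes the pairing.

Conversely, take an element of $\mathcal C(R,p)$. Color its paths and loops alternately, so that the east and north bundles are colored as for $(h^E,F^E)$. This is consistent, because no path returns to its bundle and $h^E-F^E$ changes in opposite senses across these two bundles. The second color then agrees with $F^E$ far away in the eastern half-plane. The Lipschitz bounds force it to equal $F^E$ on that whole half-plane.

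Another coloring does the same for $F^W$ in the west. Removing the dimers of $F$ leaves a function with the required jump, and the Lipschitz bounds force it outside $R$. ∎

Suppose $k=0$, let $X'$ be the apex of $R$, and let $X=(p,t)$. On a large square, $h(p)=\mathfrak S(h-F_X)$, and this saddle value depends only on the pairing. At time $0$ the pair consists of two independent Aztec diamonds. Lemma 6.1 therefore gives
$$h(p)\longrightarrow\mathfrak S(G_{X'}-G_X)\quad\text{in probability.}\tag{6}$$

### 6.3. Evaluation at time zero

Let $k>0$. Transport the class $\mathcal C(R,p)$ to time $0$ by Lemma 6.1, each loop now counting with a factor $2$. Its elements agree outside a box $\Lambda$ of macroscopic size, since each backward step enlarges the unforced region by a bounded amount.

Color the east, north and south bundles as for $(h,F)$. For each $\lambda$, this fixes the boundary values on $\partial\Lambda$ of a pair $(h_1,h_2)$, normalized by $(h^E,F^E)$. Going south along the west side, $D=h_1-h_2$ decreases to $\lambda$ at a point $z$, increases to $\lambda+4k$ at a point $z'$, and decreases again. The pairing implies:

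> $(*)$ The set $\{D\le\lambda\}$ joins $z$ to the northeast corner, and $\{D\ge\lambda+4k\}$ joins $z'$ to the southeast corner.

Let $\mathcal H$ be the set of macroscopic pairs that have these boundary values and satisfy $(*)$, for some $\lambda$ attained by a macroscopic slit function. It is compact and does not depend on the weights. Put
$$\Psi(R,p)=\min_{\mathcal H}\int_\Lambda\big(\sigma_0(x,\nabla h_1)+\sigma_0(x,\nabla h_2)\big)\,dx .$$
Condition $(*)$ is not open, so the variational principle alone gives only an upper bound on the weight of $\mathcal C(R,p)$. For the lower bound we view configurations as maps to a tree, in the spirit of [FKK].

**Lemma 6.3.** *Suppose that a lattice pair is within $m=\delta n$ of an element of $\mathcal H$, with $\delta$ small. Then its superposition can be turned into an element of $\mathcal C(R,p)$ by changing $O(mn)$ edges.*

*Proof.* **Tree-valued heights.** Let $\mathcal T$ be the segment $[\lambda,\lambda+4k]$ with two rays attached at each end, divided into edges of length $4$. Here $\lambda$ is rounded to a value attained on the lattice. Order $\mathcal T\times\mathbb R$ by
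$$(\rho,S)\le(\rho',S')\iff S'-S\ge\operatorname{dist}(\rho,\rho').$$
Over a line in $\mathcal T$ with coordinate $D$, this is the product order on $\big(\frac{S+D}2,\frac{S-D}2\big)$. Any two points lie over a common line. Projecting onto that line shows that their coordinatewise maximum and minimum are their join and meet in $\mathcal T\times\mathbb R$.

A *tree height function* is a map $(\rho,S)$ on faces whose values at any two adjacent faces, read over a common line, obey the rules for a pair of height functions. These rules are residue conditions and order inequalities, so they are preserved by joins and meets. The increments of $S$ define a double-dimer configuration, and each of its paths lies over a single edge of $\mathcal T$.

An element of $\mathcal C(R,p)$ with parameter $\lambda$ gives such a function $L^0=(\rho^0,S^0)$. Its paths correspond to distinct edges, the east–west paths to the central ones. Along $\partial\Lambda$ each of these edges is traversed exactly twice. Hence *every* tree height function with the boundary values of $L^0$ has the required pairing.

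Call the four corners of $\Lambda$ and the eight endpoints of the bundles *anchors*. Between consecutive anchors, either $S^0$ changes at maximal speed, or $\rho^0$ follows a geodesic at maximal speed. So it suffices to match $L^0$ at the anchors.

**Approximate matching.** For the given pair put $S=h_1+h_2$. Choose levels $\lambda_1=\lambda+Cm$ and $\lambda_2=\lambda+4k-Cm$. By $(*)$, the component of $\{D>\lambda_1\}$ at the northwest corner and the component of $\{D<\lambda_2\}$ at the southwest corner are disjoint, and they contain no other corner. Either may be empty.

Attach rays to the $D$-axis at $\lambda_1$ and $\lambda_2$. Map the two components to these rays by $|D-\lambda_i|$, and all other faces to the axis by $D$. At each branch point, glue together the first $Cm$ units of the two outgoing rays. This lengthens the central segment to $4k$ and gives a tree height function $L$.

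At the corners, $L$ is within $O(m)$ of $L^0$. The same holds at the other anchors, because between a corner and the next anchor the increment of $S$ is within $O(m)$ of extremal.

**Exact matching.** For each anchor $y$, take the join of $L$ with the cone $(\rho^0(y),S^0(y)-2|x-y|_1)$. Then take the meets with the cones $(\rho^0(y),S^0(y)+2|x-y|_1)$. These cones are defined on the layer and extend uniquely to the centers. Since $L^0$ lies between the lower and upper cones, the result equals $L^0$ at the anchors.

Consider one join. Put $h_\pm=\frac12\big(S\pm\operatorname{dist}(\rho,\rho^0(y))\big)$ and $c=\frac12S^0(y)-|x-y|_1$. Up to constants these are ordinary height functions. The join adds $(c-h_+)_++(c-h_-)_+$ to $S$. Each term is $O(m)$ and is monotone on each half-row and half-column. So it is nonconstant on only $O(mn)$ plaquettes. On the other plaquettes it has the same value at the center as at the corners, because $c$ is an extremal plane there. Meets are treated in the same way, and there are 24 operations in all. ∎

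**Proposition 6.4.** *For rectangles $R,R'$ of the same shape and slit positions $p,p'$,*
$$-\frac1{n^2}\log\frac{Z(R,p)Z(R',p')}{Z(R,p')Z(R',p)}\longrightarrow\Psi(R,p)+\Psi(R',p')-\Psi(R,p')-\Psi(R',p).\tag{7}$$

*Proof.* The ratio on the left is a cross-ratio of the four classes $\mathcal C$, by Lemma 6.2. Indeed, the weights of $F$ and of the exteriors of the rectangles cancel. We evaluate it at time $0$, in a common box $\Lambda$.

Proposition 2.2 and compactness bound the weight of each class above by $\exp(-n^2(\Psi-o(1)))$. For the lower bound, apply Lemma 6.3 to all pairs near a minimizer. A change of $O(\delta n^2)$ edges alters the weight by a factor $e^{o(n^2)}$ as $\delta\to0$, by uniform integrability. The number of preimages and the change in the number of colorings obey the same bound. ∎

## 7. Reconstructing the surface tension

### 7.1. The force on a slit

Fix $\sigma\in\mathcal S$. Let $E(p,k)$ be the minimum of $\int\sigma(\nabla h)$ over macroscopic slit functions on $[-1,1]\times[-1-k,1+k]$. The following is an analogue of the Peach–Koehler formula for the force on a dislocation.

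**Proposition 7.1.** *Suppose that $G$ is $C^1$ near $y$, that $s=\nabla G(y)\in N^\circ$, and that $\sigma$ is differentiable at $s$. Let $\eta>0$. For all sufficiently small $r$, and then all sufficiently small $k$, there is a constant $c_k$ such that*
$$\big|E(y+z,k)-c_k-4k\,z\wedge\nabla\sigma(s)\big|\le\eta kr$$
*on at least nine tenths of the disc $|z|<r$.*

*Proof.* Integrating the jump gives $\int b\cdot\nabla h=\text{const}+4k\,p\wedge b$ for every constant vector $b$. So we may subtract the tangent plane at $s$ and assume that $\sigma\ge0$, $\sigma(s)=0$ and $\nabla\sigma(s)=0$.

Constants $C$ below depend only on $s$. Given $\eta_1>0$, choose $\varrho$ so that $\sigma(s')\le\eta_1|s'-s|$ on a disc $|s'-s|\le\varrho$ contained in $N^\circ$. Take $M\gg1/\varrho$. Take $r$ so small that $|\nabla G-s|\le M^{-3}$ on $U=\{|x-y|<5r\}$.

**A model slit.** For a small $\kappa=\kappa(s)$ let
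$$g(x)=k\operatorname{median}\Big(-1,\frac{x_2-p_2}{k+\kappa|x_1-p_1|},1\Big).$$
Put $Y_p=-(1+s_2)\nabla g$ east of $p$ and $Y_p=(1-s_2)\nabla g$ west of $p$. Then $s+Y_p\in N$ and $|Y_p|\le Ck/|x-p|$. The field $Y_p$ has the same curl as the gradient of a slit function.

**Averaging.** Let $K$ be a twentieth of the disc $|p-y|<r$ on which $E(\cdot,k)$ is smallest, and let $c_k=\sup_KE(\cdot,k)$. Off $K$ we have $E\ge c_k$. It remains to prove $E\le c_k+\eta kr$ off a set whose measure tends to $0$ with $k$.

Let $V$ be the average over $p\in K$ of the gradients of minimizers, and let $Y$ be the average of the $Y_p$. Then $\int\sigma(V)\le c_k$ and $|Y|\le Ck/r$. On $U$ we have $V=s+Y+\nabla u$ for a Lipschitz function $u$.

Inserting a band into $G$ shows that $c_k\le\int\sigma(\nabla G)+O(k)$. By Lemma 5.1, $V\to\nabla G$ weakly as $k\to0$. By strict convexity the convergence holds in $L^1(U)$.

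The maximal inequality now shows that, for $p$ outside a set of measure $o(1)$, the means of $|\nabla u|$ over all discs about $p$, intersected with $U$, are at most $2M^{-3}$. Fix such a $p$ and normalize $u(p)=0$. Since $u$ is Lipschitz, $|u(x)|\le C|x-p|/M$ on $U$.

**Concentrating the curl at $p$.** Put
$$\theta=\min\big(1,Mk/|x-p|\big),\qquad V'=s+Y_p+\nabla\big((1-\theta)u\big).$$
Where $\theta=1$ we have $V'=s+Y_p\in N$, and this region contributes $O(M^2k^2)$ to the integral. Elsewhere
$$V'=(1-\theta)V+\theta(s+\zeta),\qquad\theta\zeta=Y_p-(1-\theta)Y-u\nabla\theta .$$
Here $|\zeta|\le C/M<\varrho$. So $V'\in N$, and by convexity $\sigma(V')\le\sigma(V)+C\eta_1k/|x-p|$.

On the annulus $2r<|x-y|<5r$ we have $V'-V=\nabla\varphi$ with $|\varphi|\le Ck$. Replace $\varphi$ by
$$\operatorname{sign}(\varphi)\Big(|\varphi|-\frac{Ck}r\big(|x-y|-2r\big)\Big)_+ .$$
At each point this either restores $V$ or changes $\zeta$ by $O(1/M)$, so the estimates persist. The new field equals $V$ near $\partial U$. Extended by $V$, it is the gradient of a slit function with slit at $p$. Thus
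$$E(p,k)\le c_k+C\eta_1kr+O(M^2k^2).$$
Choosing $C\eta_1<\eta$ completes the proof. ∎

### 7.2. Proof of Theorem 3.1

Let $\sigma_t$ and $\sigma_t'$ be limits of convergent subsequences at time $t$, coming from one or two admissible sequences with the same $\sigma_0$. Fix a point $x$ at which both have blow-ups. Write $\sigma=\sigma_t(x,\cdot)$ and $\sigma'=\sigma'_t(x,\cdot)$. We show that $\sigma=\sigma'$ for a.e. $x$.

**The difference is affine.** The right sides of (6) and (7) depend only on $\sigma_0$. Apply these formulas to rectangles of size $2^{-j}$ near $x$, with $n_j$ growing fast, and use the variational principle in the blow-ups.

By (6), $\sigma$ and $\sigma'$ have the same limit shape $G$. By (7), for all $y^1,y^2$ and $k$, they have the same function
$$z\longmapsto E(y^1+z,k)-E(y^2+z,k),$$
up to an additive constant.

Let $s^1,s^2\in N^\circ$ be points where both $\sigma$ and $\sigma'$ are differentiable, and choose $y^1,y^2$ by Proposition 5.2. The four estimates from Proposition 7.1 hold together on six tenths of the disc. Letting $\eta\to0$ gives
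$$\nabla\sigma(s^1)-\nabla\sigma(s^2)=\nabla\sigma'(s^1)-\nabla\sigma'(s^2).$$
So $\sigma'-\sigma$ is affine.

**Two vertices of $N$.** The planes of slope $(1,\pm1)$ use only edges of weight $1$. A layer within $\delta$ of such a plane differs from it on a fraction $O(\delta)$ of the plaquettes. For a.e. $x$ the means of $a_\pm$ stay bounded in the blow-up, so $\log^+a_\pm$ is uniformly integrable there. The total weight of these layers therefore lies between $1$ and $e^{o(n^2)}$. Hence $\sigma$ and $\sigma'$ vanish at $(1,\pm1)$, and
$$\sigma'-\sigma=c\,(1-s_1).$$

**The measures $\alpha^t_\pm$.** At time $0$, uniform integrability and the same comparison show that a frozen region has the weight predicted by $\sigma_0$. In particular $\alpha^0_\pm=-\sigma_0(x,(-1,\pm1))\,dx$.

Consider a space-time parallelogram with sides $\beta,\gamma$ parallel to $(d_\pm,1)$ and $(-d_\pm,1)$. By (2), the product of $q_\pm$ over it telescopes to
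$$\frac{T(X+\beta)T(X+\gamma)}{T(X)T(X+\beta+\gamma)}.$$
Each of the four creases in the end of $F_X$ is moved by only one of $\beta,\gamma$. So this is a cross-ratio of Aztec partition functions, and at time $0$ its exponential rate is determined by $\sigma_0$.

Since $\log q_\pm\le0$, it follows that the space-time measures $n^{-3}\sum\log q_\pm\,\delta_{(u,t)/n}$ converge to limits determined by $\sigma_0$. The conservation laws show that no mass concentrates on a time slice. Now take logarithms in the first equation of (2), multiply by a test function moving with velocity $-d_\pm$, and sum by parts. This proves that $\alpha^t_\pm$ exist and depend only on $\sigma_0$.

**The constant $c$.** The lowest layer of an Aztec diamond centered at $0$, with apex at time $t-r$, is $|x_1-x_2|-r$. The lowest cover has weight $\prod a_+$, the product being over the half of the square above the diagonal.

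The forward chain produces this cover exactly when it makes the lower choice at every diagonal plaquette at every step. Its probability is therefore $\prod q_+$ over a space-time triangle. The partition function of the diamond is the quotient of these two products. By the previous step its exponential rate, averaged over translations of the diamond, is determined by $\sigma_0$.

Passing to the blow-ups gives $\int_{Q_0}\sigma(\nabla G)=\int_{Q_0}\sigma'(\nabla G)$. Since $\int_{Q_0}(1-\partial_1G)=4$, we get $c=0$. ∎

## 8. The hydrodynamic equation

Assume the hypotheses of Theorem 3.2. Consider a truncated pyramid
$$\mathcal P=\{|x-x_0|_\infty\le L-(t-t_0),\ t_0\le t\le t_1\}\subset\Omega .$$
Let $h$ be a smooth solution of
$$\partial_th=v(x,t,\nabla h)\tag{8}$$
near $\mathcal P$, with $\nabla h\in N^\circ$. As in [CT], we read off the speed of growth from Aztec diamonds.

**Lemma 8.1.** *If the forward chain starts within $\delta$ of $h$ on the base of $\mathcal P$, it stays within $2\delta$ of $h$ on $\mathcal P$ with probability tending to $1$. The same holds for the backward chain, with values prescribed within $\delta$ of $h$ on the top and lateral faces. The convergence is uniform in the prescribed data.*

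*Proof.* Fix $\eta>0$ and $(x,t)\in\mathcal P$. Let $s=\nabla h(x,t)$, and take $G$ and $y$ from Proposition 5.2 for $\sigma_t(x,\cdot)$. Run the forward chain from the cone with apex $(x-\ell y,t-\ell)$.

In coordinates $(x',\tau)$ centered at the apex, its limit shape is $\tau G(x'/\tau)+o(\ell)$ for $\tau\le2\ell$. This follows from Proposition 2.2, Lemma 5.1 and the continuity of $\sigma$. The function $\tau G(x'/\tau)$ is $C^1$ near our point, with space-time gradient $(s,v(x,t,s))$.

Choose $\gamma$ small, then $\ell$ small, and put $\varepsilon=\gamma\ell$. Within distance $3\varepsilon$ of $(x,t)$, the limit shape then differs from $h$ by a constant plus at most $\eta\varepsilon$. These choices are uniform on $\mathcal P$.

Couple the given chain with finitely many such comparison processes, using the same random choices. By monotonicity and finite speed of propagation, its distance from $h$ grows by $O(\eta\varepsilon)$ in each time step $\varepsilon$, with probability tending to $1$. Summing over the steps and taking $\eta,\varepsilon$ small proves the first claim.

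For the backward chain use apexes in the future. At time distance $\tau$ the profile is $-\tau G(-x'/\tau)$, which has the same space-time gradients. At points within $O(\varepsilon)$ of the lateral faces, use instead the Lipschitz bound $\delta+O(\varepsilon)$. ∎

*Proof of Theorem 3.2.* Let $I_0(h)$ and $I_1(h)$ be the integrals of $\sigma(x,t,\nabla h)$ over the base and top of $\mathcal P$. For a trajectory of layers in $\mathcal P$, let $\xi$ denote their boundary values. Multiplying the identities (3) gives
$$\text{weight(base)}\cdot\mathbb P^{\rightarrow}(\text{trajectory}\mid\text{base})=c(\xi)\cdot\text{weight(top)}\cdot\mathbb P^{\leftarrow}(\text{trajectory}\mid\text{top},\xi),$$
where $c(\xi)$ depends only on $\xi$.

Sum over trajectories close to $h$. By Proposition 2.2 and Lemma 8.1, applied to both sides,
$$\sum_{\xi\text{ within }\delta\text{ of }h}c(\xi)=\exp\big(-n^2(I_0(h)-I_1(h)+o(1))\big)$$
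as $n\to\infty$ and then $\delta\to0$. So $I_1(h)-I_0(h)$ depends only on the values of $h$ on the lateral faces.

Now work where $\sigma$ and $v$ are smooth. Equation (8) can be solved locally with any prescribed spatial 2-jet, and the flow of $\Xi$ transports the graph of $\nabla h$. Perturb the initial data by a multiple of a compactly supported function $\varphi$. For short times the lateral values do not change, and to first order $\varphi$ is transported along the characteristics.

The first variation of $I$ is $-\int\varphi\operatorname{div}\big(\nabla_s\sigma(x,t,\nabla h)\big)dx$. This is the integral of $-\varphi\,\omega$ over the graph of $\nabla h$. We have shown that it is constant in time, for every $\varphi$. Hence $\partial_t\omega+\mathcal L_\Xi\omega$ vanishes on the graph of every symmetric matrix. It is therefore a scalar multiple of $\omega_0=\sum ds_i\wedge dx_i$.

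Direct computation gives
$$\omega\wedge\omega_0=0,\qquad\omega\wedge\omega=f\,\omega_0\wedge\omega_0 .$$
The flow preserves $\omega_0$. So the first identity forces the scalar to vanish, and the second then gives (5). ∎

## Appendix A. The variational principle

We prove Proposition 2.2 by the method of [CKP]. Changing a configuration in a region $A$ costs at most a factor $e^{Cn^2\nu_n(A)}$, counting both weights and multiplicities. We use two estimates.

**(a) Upper bound.** Let $Q$ be a square of side $\ell$, centered at $0$, and let $Q'=(1-\kappa)Q$. For $y\in Q'$, $z\in\partial Q$ and $s\in N$,
$$|(1-\kappa)s\cdot z-s\cdot y|\le|(1-\kappa)z-y|_1<|z-y|_1 .$$
So there is $\delta(\kappa)>0$ such that any layer on $Q'$ within $\delta\ell$ of $s\cdot x$ extends to $Q$ with boundary values $\lfloor s'\cdot x\rfloor$, whenever $|s'-(1-\kappa)s|\le\delta$. The layers on $Q$ within $\delta\ell$ of $s\cdot x$ therefore have total weight at most $Z(Q,s')\,e^{Cn^2\nu_n(Q\setminus Q')}$.

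**(b) Lower bound.** Let $h$ be piecewise affine with rational slopes in $N^\circ$. Take small disjoint dyadic squares inside its pieces, and let $A$ be their complement. Fix a lattice approximation of $h$ on $A$, equal to $\lfloor\nabla h\cdot x\rfloor$ plus a constant on the boundary of each square. The layers near $h$ obtained by filling in the squares have total weight at least $e^{-Cn^2\nu_n(A)}\prod_QZ(Q,\nabla h)$.

**Compactness.** Pass to a subsequence along which $\nu_n\to\nu$ and all the limits $m(Q,s)$ exist. Gluing shows that $m(\cdot,s)$ is subadditive. So $m(Q,s)/|Q|$ is an $L^1$-bounded dyadic submartingale, and it converges a.e. The limit satisfies $|\sigma|\le C\,d\nu/dx$.

**Blow-up.** For a.e. $x$, the magnifications of $\nu$ converge to a multiple of Lebesgue measure. By the theorems of Egorov and Lusin, a.e. $x$ is also a density point of a set on which $m(Q,s)/|Q|$ converges uniformly and $\sigma(\cdot,s)$ is continuous. A fixed dyadic square of the magnified picture meets this set for large $j$. So its normalized value of $m$ tends to $\sigma(x,s)$. A diagonal choice of $n_j$ proves part 3.

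**Convexity.** In a blow-up, apply (b) to fine laminates of two rational slopes, with affine boundary values. This shows that $\sigma(x,\cdot)$ is convex on rational slopes. Being bounded and convex on a polygon, it extends continuously to $N$.

**Part 2.** A Lipschitz function is differentiable a.e. So (a) applies on all small dyadic squares outside a set of small area, with $s'$ taken from a finite rational set. By absolute continuity, the exceptional squares and the collars $Q\setminus Q'$ have small $\nu$-measure. Refining the squares and then letting $\kappa\to0$ gives the upper bound. For the lower bound, approximate $h$ by functions as in (b) whose gradients converge a.e., and use dominated convergence.

For flexible boundary values, first replace $h$ by $(1-\theta)h+\theta h^*$, where $h^*$ is a flexible extension. In the interior this function lies strictly between the minimal and maximal extensions of the boundary values. Take the median of a nearby layer and the two extreme lattice extensions. This imposes the boundary values and changes only a thin collar. Then let $\theta\to0$.

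For slit functions, take $h^*$ from Section 6.2. Rounding down preserves the jump and the boundary conditions. Fix the rounded trace on the line $x_1=p_1$, and apply the preceding argument to the two rectangles.

**The Monge–Ampère inequality.** We use the following consequence of the Harnack property [KOS, Section 5]. The surface tension of positive periodic weights satisfies $\det D^2\sigma=\pi^2$ in $N^\circ$, away from finitely many slopes, when each dimer changes the height by one. With our normalization of heights the constant is $c_0$.

Take a sequence with constant surface tension $\sigma$ that satisfies the hypotheses of part 2. Extend its weights periodically from a square $Q$, and let $\sigma^{(n)}$ be the resulting surface tensions. Tiling by translates of $Q$ gives $\limsup\sigma^{(n)}\le\sigma$ on $N^\circ$. Dropping the constraints between translates gives, for every $b\in\mathbb R^2$,
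$$\sigma^{(n)}(s)\ge b\cdot s-\frac1{n^2|Q|}\log\sum_h\text{weight}(h)\,e^{n^2\int_Qb\cdot\nabla h},$$
where the sum is over layers on $Q$ modulo constants. By part 2, the right side tends to $b\cdot s-\max_{s'}\big(b\cdot s'-\sigma(s')\big)$. Hence $\sigma^{(n)}\to\sigma$ on $N^\circ$.

Monge–Ampère measures converge weakly under convergence of convex functions, so $\sigma\in\mathcal S$. Applying this to blow-ups completes part 1. ∎
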